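\documentclass[notitlepage,leqno,10pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{rem}[lem]{Remark}
\newtheorem{cor}[lem]{Corollary}
\newenvironment{pf}{\noindent{\sc Proof}.\enspace}{\hfill\rule{2mm}{2mm}\medskip}
\newenvironment{pfn}[1]{\noindent{\sc Proof} of #1.\enspace}{\hfill\rule{2mm}{2mm}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\sn}{\operatorname{sn}}

\title{\bf Proof of Zhou's conjecture on constant mean curvature hypersurfaces in asymptotically flat manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
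\maketitle

\begin{center}{\bf Abstract}\end{center}
In this paper, we prove that every complete asymptotically flat manifold of dimension $3\le n\le 7$ contains, for every $c>0$, a closed almost embedded hypersurface of constant mean curvature $c$, as conjectured by Zhou \cite{zicm}. We assume nothing on the scalar curvature or the mass, whereas the theorem of Mazurowski-Zhu \cite{mz} requires dimension three and nonnegative scalar curvature. The result also holds in asymptotically hyperbolic manifolds when $c>n-1$, and for positive prescribed mean curvatures which approach $c$ fast enough. We follow the idea by which Mayer-Ndiaye \cite{mn} avoid the positive mass theorem in the boundary Yamabe problem: in the barycenter technique of Bahri-Coron \cite{bc}, the interaction of many bubbles outweighs an error of unknown sign.

\begin{center}{\bf AMS subject classification: 53A10, 53C42, 49Q20, 58E12.}\end{center}

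\section{Introduction and statement of the results}
In 2019 Zhou-Zhu \cite{zz} proved that a closed Riemannian manifold of dimension $3\le n\le 7$ contains a closed almost embedded hypersurface of any given constant mean curvature $c>0$. Zhou \cite{zicm} then conjectured that such hypersurfaces exist, for every $c>0$, in every asymptotically flat manifold of these dimensions. Under suitable hypotheses, perturbation methods give spheres when $c$ is very small or very large, see Huisken-Yau \cite{hy}, Ye \cite{ye} and Pacard-Xu \cite{px}. For arbitrary $c$, Mazurowski \cite{maz} developed a one-parameter min-max scheme which applies when the mountain pass value of the manifold is strictly below the Euclidean one. Mazurowski-Zhu \cite{mz} obtained this strict inequality, and hence existence, for asymptotically flat three-manifolds with scalar curvature $R_g\ge0$, and for asymptotically hyperbolic three-manifolds with $R_g\ge-6$ and $c>2$. To our knowledge, the conjecture has remained open for general metrics in every dimension.

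\medskip\noindent
Our aim is to prove the conjecture without establishing any strict inequality of this kind. We first describe the setting. Let $\kappa\in\{0,1\}$ and let $(\M,g_0)$ be the simply connected $n$-dimensional space form of curvature $-\kappa$. In polar coordinates $g_0=dr^2+\sn(r)^2d\theta^2$, where $\sn r=r$ if $\kappa=0$ and $\sn r=\sinh r$ if $\kappa=1$. A smooth complete connected manifold $(M,g)$ without boundary is called {\em asymptotic to} $\M$ if the complement of a compact set is a finite nonempty union of ends, each identified with $\{r>r_0\}\subset\M$, on which
\begin{equation}\label{decg}
|g-g_0|+\sn(r)\left(|\nabla g|+|\nabla^2g|\right)\longrightarrow0\quad\text{as }r\to\infty.
\end{equation}
Norms and derivatives are those of $g_0$. This covers the asymptotically flat manifolds of any order $\tau>0$, for which $|g-g_0|+r|\nabla g|+r^2|\nabla^2g|=O(r^{-\tau})$. It also covers the asymptotically hyperbolic manifolds of any order $\tau>1$, for which $|g-g_0|+|\nabla g|+|\nabla^2g|=O(e^{-\tau r})$. We fix a constant $c>(n-1)\kappa$ and a smooth function $h>0$ on $M$ with
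\begin{equation}\label{dech}
|h-c|+r|\nabla h|\longrightarrow0\quad\text{as }r\to\infty,\qquad\liminf_{r\to\infty}\,\sn(r)(h-c)\ge0.
\end{equation}

An immersed hypersurface is {\em almost embedded} if it is locally a union of embedded sheets, each lying on one side of the others. Given a smooth function $f$, an {\em $f$-domain} is a nonempty relatively compact open set $\Omega$ bounded by a smooth closed almost embedded hypersurface, which is embedded outside a set of zero area and has mean curvature $f$ for the normal pointing out of $\Omega$. Our convention gives the unit ball of $\R^n$ the mean curvature $n-1$. The $f$-domains are critical points of the energy
\begin{equation}
\A^f(\Omega):=P(\Omega)-\int_\Omega f\,dV_g,
\end{equation}
where $P$ is the perimeter. We write $\A:=\A^h$, and we let $\omega$ be the value of $\A^c$ on a ball of $\M$ with mean curvature $c$. Our main result is the following.

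\begin{thm}\label{main}
Let $3\le n\le7$, let $(M,g)$ be asymptotic to $\M$, and let $h>0$ satisfy \eqref{dech} with $c>(n-1)\kappa$. Then $M$ contains an $h$-domain. More precisely, either $M$ contains an $h$-domain $\Omega$ with $\A(\Omega)<\omega$, or it contains infinitely many $h$-domains.
\end{thm}
The choice $h\equiv c$ gives Zhou's conjecture and its hyperbolic counterpart.

\begin{thm}\label{cmc}
Every complete asymptotically flat manifold of dimension $3\le n\le7$ contains, for every $c>0$, a smooth closed almost embedded hypersurface of constant mean curvature $c$ which encloses a bounded region. The same is true for asymptotically hyperbolic manifolds of order $\tau>1$ and every $c>n-1$.
\end{thm}
When the geometry at infinity has the sign which is unfavourable for the mountain pass method, we obtain infinitely many solutions.

\begin{thm}\label{many}
In the setting of Theorem \ref{main}, there are infinitely many $h$-domains in each of the following cases.\\
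1) On one end, $g=g_0$ and $h\le c$ for $r$ large.\\
2) $h\equiv c$, and one end is asymptotically flat of order $\tau>0$ with $r^{2+2\tau}R_g\to-\infty$.
\end{thm}

\begin{rem}
For $M=\R^n$ these theorems concern Problem 59 of Yau \cite{yau}, on closed hypersurfaces of prescribed mean curvature. They give existence for every positive $h$ with $|h-c|+|\nabla h|=o(1/r)$, without symmetry, monotonicity or smallness. We obtain no control on the topology of the solutions, and we do not know whether they are embedded. Unlike \cite{mz}, we do not treat manifolds with boundary.
\end{rem}

\noindent
Let us explain the strategy. The energy $\A$ loses compactness through balls which drift to infinity, each carrying the energy $\omega$. These are the bubbles of the problem. A distant bubble has energy $\omega$ plus a small error, which plays the role that the mass has in the Yamabe problem. The mountain pass method needs this error to be negative. Mayer-Ndiaye \cite{mn} point out that the argument of Bahri-Coron \cite{bc} needs only quantization, strong interaction, and a {\em bound} on the mass. We show that all three are available here. Quantization comes from the Heintze-Karcher inequality. Strong interaction comes from the submodularity of the perimeter: two overlapping balls lose a definite amount of energy. The bound comes from \eqref{decg} and \eqref{dech}.

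Our bubbles, unlike those of \cite{mn}, do not interact at a distance, so they must be forced to collide. We therefore put $p$ of them on a common circle of a large coordinate sphere. If the radius $R$ of the sphere is such that $\sn R$ is a small multiple of $p$, then two bubbles always overlap, while the sum of the $p$ errors tends to zero as $p\to\infty$. If the errors are positive, a topological argument then produces a min-max level slightly above $p\omega$. Such a level cannot be made of bubbles alone.

\medskip\noindent
Several other ideas are borrowed. Bahri-Brezis \cite{bb} placed bubbles on cycles of low dimension. The use of configurations in a common fiber of a map, paired modulo two with a compact family of configurations under local mass constraints, appears in the recent solution of the Bahri-Brezis conjecture by Chen-Ma \cite{cm}. Our compact family is the one of Gromov \cite{gr}. Lowering the prescribed curvature near infinity and excluding spurious solutions by a balancing identity is an idea of Mazurowski \cite{maz}. Lemma \ref{quant} adapts arguments of Montiel-Ros \cite{mr} and Julin-Niinikoski \cite{jn}. Lemma \ref{red} is a reduction in the manner of \cite{ye,px}, and Lemma \ref{local} uses the penalization method of \cite{cl,afm}.

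\medskip\noindent
The paper is organized as follows. Section \ref{prel} contains the min-max theorem that we use, the construction of the bubbles, and a topological lemma. In Section \ref{secq}, we show that min-max levels are quantized up to the energy of a solution. In Section \ref{secm}, we estimate the energy of unions of many balls. In Section \ref{sect}, we carry out the topological argument and prove the theorems.

\section{Notation and preliminaries}\label{prel}
From now on $(M,g)$, $h$ and $c$ are as in Theorem \ref{main}, and $\N=\{0,1,\dots\}$. We write $M(R)$ for the compact set obtained by removing $\{r>R\}$ from every end. We single out one end, called the first, and $R\theta$ denotes its point with polar coordinates $(R,\theta)$, where $\theta\in S:=S^{n-1}$. Open balls are denoted by $B(x,t)$ for $g$ and by $D(x,t)$ for $g_0$. Volumes are denoted by $|E|$ and $|E|_0$. The symmetric group on $p$ letters is $\sigma_p$, and $C$ is a constant which may change from line to line. If $\kappa=1$, integrating \eqref{decg} along rays improves the decay of $g-g_0$. So in both cases
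\begin{equation}\label{decg2}
\kappa|g-g_0|+|\nabla g|+|\nabla^2g|=o(1/\sn r).
\end{equation}

Let $v(t)$ be the volume of a ball of radius $t$ in $\M$, so that $v'(t)$ is its perimeter. For $a>(n-1)\kappa$, set $e_a:=v'-av$. Then $e_a'=v'\,((n-1)\sn'/\sn-a)$. Hence $e_a$ has a unique maximum point $\rho_a$, which is nondegenerate, and $e_a(t)\to-\infty$ as $t\to\infty$. The number $\omega_a:=e_a(\rho_a)$ is positive, and it is continuous and decreasing in $a$. Since $n\ge3$, the function $v'-(n-1)\kappa v$ is unbounded above, and so
\begin{equation}\label{blow}
\omega_a\longrightarrow+\infty\quad\text{as }a\downarrow(n-1)\kappa.
\end{equation}
We have $\omega=\omega_c$. We put $\rho:=\rho_c$ and fix $T>1$ with $e_c(T\rho)<0$.

\medskip\noindent
We now recall the min-max theory on a closed manifold $N$ of dimension $3\le n\le7$. Let $\mathcal C(N)$ be the space of sets of finite perimeter. Besides the $L^1$ topology it carries the $\F$-metric, in which convergence means $L^1$ convergence together with varifold convergence of the boundaries. By Reshetnyak's theorem, this is the same as $L^1$ convergence together with convergence of the perimeters.

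Let $(X,Z)$ be a compact polyhedral pair, regarded as a pair of cubical complexes, and let $\Phi_0:X\to\mathcal C(N)$ be $\F$-continuous. A sequence of $\F$-continuous maps $\Phi_i:X\to\mathcal C(N)$ is {\em admissible} if there are $L^1$-continuous homotopies $\Psi_i$ from $\Phi_i$ to $\Phi_0$ such that $\F(\Psi_i(s,x),\Phi_0(x))\to0$ uniformly for $(s,x)\in[0,1]\times Z$. The {\em width} of $\Phi_0$ for $\A^f$ is
$$\W:=\inf_{(\Phi_i)\text{ admissible}}\ \limsup_{i\to\infty}\ \max_X\A^f\circ\Phi_i.$$
The following is contained in Theorems 3.1 and 2.6 of Zhou \cite{zmo}, which build on \cite{zz,zz2}.

\begin{thm}\label{zhou}
1) If $f$ is a positive Morse function and $\W>\max\{0,\max_Z\A^f\circ\Phi_0\}$, then there is an $f$-domain $\Omega$ with $\A^f(\Omega)=\W$ whose boundary has weak Morse index at most $\dim X$.\\
2) Let $f_i$ be positive Morse functions converging smoothly to $f$, and let $\Omega_i$ be $f_i$-domains with bounded perimeters and bounded weak indices. Then a subsequence of $\partial\Omega_i$ converges, possibly with multiplicity, to a smooth closed almost embedded hypersurface of mean curvature $f$. The convergence holds as varifolds, and it is smooth and graphical outside a finite set.
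\end{thm}
The weak index is used only to pass from 1) to 2) in the next proof.

\begin{cor}\label{mm}
If $f$ is any smooth positive function and $\W>\max\{0,\max_Z\A^f\circ\Phi_0\}$, then there is an $f$-domain $\Omega$ with $\A^f(\Omega)=\W$.
\end{cor}
\begin{pf}
Replacing $f$ by $\tilde f$ changes the width by at most $\|f-\tilde f\|_{L^1}$. So we may apply 1) to Morse functions $f_i\to f$. The resulting domains $\Omega_i$ have bounded perimeters, and 2) applies. Outside the finite set, $\partial\Omega_i$ is locally a union of ordered graphs whose outer normals alternate. Two consecutive limit graphs therefore have mean curvatures $f$ and $-f$ for the same direction. Since $f>0$, they agree only on a null set. Hence the limit has multiplicity one, it bounds the $L^1$ limit $\Omega$ of $\Omega_i$, and $P(\Omega_i)\to P(\Omega)$.
\end{pf}

\noindent
Next, we construct the bubbles. Fix a smooth orthonormal frame on $\M$. For $x$ in the first end, it gives $g_0$-normal coordinates $y\in\R^n$ centered at $x$. In these coordinates $(g,h)\to(g_0,c)$ in $C^2_{loc}\times C^1_{loc}$ as $r(x)\to\infty$. For a function $w\ge0$ on $S$, we set
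$$E_x(w):=\{y=s\theta:\ 0\le s<w(\theta)\},\qquad J_x(w):=\A(E_x(w)).$$
The limit functional $J_\infty$ has the constant $\rho$ as a critical point, with
\begin{equation}\label{hess}
J_\infty''(\rho)[u,u]=\sn(\rho)^{n-3}\int_S\left(|\nabla u|^2-(n-1)u^2\right)d\theta.
\end{equation}
This form is negative on the constants, vanishes on the functions $\lambda\cdot\theta$ with $\lambda\in\R^n$, and is coercive in $H^1(S)$ on the orthogonal complement of both.

\begin{lem}\label{red}
There is $\bar R$ such that, for $r(x)\ge\bar R$, there exist $w_x\in C^1(S)$ and $\lambda_x\in\R^n$ depending smoothly on $x$ with
\begin{equation}\label{ls}
\int_Sw_x\,\theta\,d\theta=0,\qquad J_x'(w_x)u=\int_S(\lambda_x\cdot\theta)\,u\,d\theta\quad\text{for all }u\in C^1(S).
\end{equation}
As $r(x)\to\infty$, we have $w_x\to\rho$ in $C^1$ and $\lambda_x\to0$. Moreover, $\varphi(x):=J_x(w_x)$ has the following properties.\\
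1) If $d\varphi(x)=0$, then $E_x(w_x)$ is an $h$-domain.\\
2) $\max_{0\le t\le T}J_x(tw_x)=\varphi(x)$ and $J_x(Tw_x)<0$.
\end{lem}
\begin{pf}
The Euler-Lagrange operator of $J_x$ is quasilinear, and its coefficients involve $g$, $\nabla g$ and $h$. As a map from a neighborhood of $\rho$ in $W^{2,2n}(S)\subset C^1(S)$ to $L^{2n}(S)$, it converges in $C^1$ to that of $J_\infty$. By \eqref{hess}, the limit linearization is invertible on the orthogonal complement of the functions $\lambda\cdot\theta$. The implicit function theorem gives a locally unique pair $(w_x,\lambda_x)$ satisfying \eqref{ls}, with the stated limits. By uniqueness, $E_x(w_x)$ does not depend on the frame.

To prove 1), take $\xi\in\R^n$ and the Killing field $Q$ of $\M$ with $Q(x)=\xi$ and $\nabla Q(x)=0$. Move $x$ and the frame by the flow of $Q$. The radial component of $Q$ at $s\theta$ is $\xi\cdot\theta$. So the boundary of $E_x(w_x)$ moves with radial speed $\dot w+\xi\cdot\theta+O(|\xi|\,\|\nabla w_x\|_\infty)$, where $\int_S\dot w\,\theta\,d\theta=0$. Thus
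$$d\varphi(x)\xi=\int_S(\lambda_x\cdot\theta)\left(\xi\cdot\theta+o(1)|\xi|\right)d\theta.$$
Taking $\xi=\lambda_x$, we see that $d\varphi(x)=0$ forces $\lambda_x=0$ when $\bar R$ is large. Then $w_x$ is smooth by elliptic regularity, and 1) follows.

The function $t\mapsto J_x(tw_x)$ converges to $e_c(t\rho)$ uniformly on $[0,T]$, and in $C^2$ near $t=1$. Its derivative at $t=1$ vanishes by \eqref{ls}. This gives 2).
\end{pf}

\noindent
The bubble $E_x(w_x)$ minimizes the energy once its volume and its center are fixed. To express this, for a measurable set $E$ we put $E':=E\cap D(x,\rho+2)$ and
\begin{equation}\label{mom}
\m_x(E):=\left(|E'|_0-|E_x(w_x)|_0,\ \int_{E'}\frac{y\,dy}{\max\{|y|,\rho/2\}^n}\right)\in\R\times\R^n.
\end{equation}
This is continuous in $(x,E)$ and uniformly Lipschitz in $E$ for the $L^1$ distance. If $\rho/2<w<\rho+2$, the second component of $\m_x(E_x(w))$ is exactly $\int_Sw\,\theta\,d\theta$. We define $\m_\infty$ on subsets of $\M$ by the same formula at the origin, with $v(\rho)$ in place of $|E_x(w_x)|_0$. We shall use the following observation:
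\begin{equation}\label{refl}
\begin{array}{l}
\text{if $z\ne0$, $t<\rho+1$ and $D(z,t)$ meets $D(0,\rho+2)$, then the second}\\
\text{component of $\m_\infty(D(z,t))$ has positive scalar product with $z$.}
\end{array}
\end{equation}
Indeed, the reflection in $\{y\cdot z=0\}$ maps the part of $D(z,t)\cap D(0,\rho+2)$ where $y\cdot z<0$ into the part where $y\cdot z>0$, and the image misses a set of positive measure.

\begin{lem}\label{local}
There are $\Lambda,\eta>0$ such that, after enlarging $\bar R$, for $r(x)\ge\bar R$ and every set $E\subset D(x,\rho+2)$ of finite perimeter, there holds
$$\A(E)+\Lambda|\m_x(E)|\ge\varphi(x)+\eta\,|E\setminus D(x,\rho+1)|.$$
\end{lem}
\begin{pf}
Choose $\Lambda>1$ with $e_c(t)+(\Lambda-1)|v(t)-v(\rho)|\ge\omega$ on $[0,\rho+2]$. By the isoperimetric inequality of $\M$, every $E\subset D(0,\rho+2)$ satisfies
$$P_{g_0}(E)-c|E|_0+\Lambda|\m_\infty(E)|\ge\omega+|\m_\infty(E)|.$$
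If the left side is at most $\omega$, then $E$ is a ball of radius $\rho$ with $\m_\infty(E)=0$. By \eqref{refl}, this means $E=D(0,\rho)$.

Suppose that the lemma fails for this $\Lambda$. Then there are $\eta_k\to0$ and $x_k$ with $r(x_k)\to\infty$ such that the minimum of
$$\mathcal P_k(E):=\A(E)+\Lambda|\m_{x_k}(E)|-\eta_k|E\setminus D(x_k,\rho+1)|$$
over the subsets of $D_k:=D(x_k,\rho+2)$ is less than $\varphi(x_k)$. Let $E_k$ be a minimizer. Since $\varphi(x_k)\to\omega$, compactness and lower semicontinuity show that $E_k\to D(0,\rho)$ in $L^1$, in the coordinates $y$.

By minimality, $P(E_k)\le P(E)+C|E\triangle E_k|$ for all $E\subset D_k$. This extends to all $E\subset D(x_k,\rho+3)$, because the divergence theorem, applied to the unit normal field of the spheres around $x_k$, gives $P(E\cap D_k)\le P(E)+C|E\setminus D_k|$. Now, if sets satisfy such an inequality with a uniform constant and converge in $L^1$ to a smooth set, then their boundaries converge in $C^1$ (see \cite[Chapters 21 and 26]{mag}, and \cite{ds} for variable coefficients). Therefore $E_k=E_{x_k}(w_{x_k}+u_k)$ with $u_k\to0$ in $C^1$, and the last term of $\mathcal P_k(E_k)$ vanishes.

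Put $\m_k:=\m_{x_k}(E_k)$. Its second component is $\int_Su_k\theta\,d\theta$, and its first is $\sn(\rho)^{n-1}\int_Su_k\,d\theta+o(\|u_k\|_{L^2})$. Taylor's formula, \eqref{ls} and \eqref{hess} give
$$\A(E_k)-\varphi(x_k)\ge-|\lambda_{x_k}||\m_k|+C^{-1}\|u_k\|_{H^1}^2-C|\m_k|^2\ge-o(1)|\m_k|.$$
Hence $\mathcal P_k(E_k)\ge\varphi(x_k)$ for large $k$, a contradiction.
\end{pf}

\noindent
We end this section with the topological ingredients. Let a finite group $\Gamma$ act freely on a manifold $\mathcal M$, and linearly on a vector space of the same dimension. An equivariant continuous map between them is a section of a vector bundle over $\mathcal M/\Gamma$. If its zero set in an invariant open set is compact, it has there a {\em zero count} in $\mathbb Z_2$, namely its intersection number with the zero section. When the zeros are regular, this is the parity of the number of their orbits. The count is unchanged if the open set is shrunk around the zeros. It is constant along a homotopy on an invariant open subset of $\mathcal M\times[0,1]$ in which the zero set is compact.

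For $p$ a power of two, define $\hat K_p\subset(\R^{n-1})^p$ by $\hat K_1:=\{0\}$ and
$$\hat K_{2p}:=\left\{\left(u+\tfrac{y_1}4,\dots,u+\tfrac{y_p}4,-u+\tfrac{y'_1}4,\dots,-u+\tfrac{y'_p}4\right):\ u\in S^{n-2},\ y,y'\in\hat K_p\right\}.$$
By induction, the points of each configuration are distinct, have sum zero, and have norm at most $4/3$. Let $G_1$ be trivial, and let $G_{2p}\subset\sigma_{2p}$ be generated by $G_p\times G_p$ and the exchange of the two halves. Then $G_p$ has order $2^{p-1}$ and acts freely on $\hat K_p$. Let $K_p\subset S^p$ be the image of $\hat K_p$ under the chart $y\mapsto(y/2,\sqrt{1-|y|^2/4})$. Finally, let $\pi$ be the projection to the first $n-2$ coordinates, and put
$$\Pi(\theta_1,\dots,\theta_p):=[\pi\theta_1,\dots,\pi\theta_p]\in(\R^{n-2})^p/\text{diagonal}.$$

\begin{lem}\label{cycle}
$K_p$ is a closed manifold of dimension $(n-2)(p-1)$. The zeros of $\Pi|_{K_p}$ are regular and form one $G_p$-orbit.
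\end{lem}
\begin{pf}
The recursion parametrizes $\hat K_p$ by $p-1$ vectors $u_j\in S^{n-2}$. This parametrization is the restriction of a linear isomorphism from $(\R^{n-1})^{p-1}$ onto the tuples of sum zero, and it commutes with $\pi$. So, up to a linear isomorphism, $\Pi|_{K_p}$ is the map $(u_j)\mapsto(\pi u_j)$. This map has $2^{p-1}$ zeros, all regular, and $G_p$ acts freely on them.
\end{pf}

\section{Quantization of the min-max levels of $\A$}\label{secq}
In this section, we approximate $M$ by closed manifolds and study the limits of the widths. For $L$ large, take a closed manifold of constant curvature $-\kappa$ and injectivity radius greater than $6L$, which contains one ball of radius $6L$ for each end of $M$, these balls being disjoint. We can use a large torus if $\kappa=0$, and a suitable finite cover of a closed hyperbolic manifold if $\kappa=1$ (by \cite{bo} and residual finiteness). Remove the concentric balls of radius $5L$ and glue in $M(5L)$. This gives a closed manifold $M_L$, in which $M_L\setminus M(R)$ is connected for $r_0<R\le5L$.

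Fix smooth functions $\chi,\zeta:[0,\infty)\to[0,1]$. We require $\chi=1$ on $[0,4]$ and $\chi=0$ on $[5,\infty)$. We require $\zeta=1$ on $[0,1]$, $\zeta'<0$ on $(1,2)$ and $\zeta=0$ on $[2,\infty)$. Fix also $c_*\in((n-1)\kappa,c)$. For $a\in((n-1)\kappa,c_*]$, we define on $M_L$
$$g_L:=g_0+\chi(r/L)(g-g_0),\qquad h_{L,a}:=a+\zeta(r/L)(h-a).$$
These are understood to be $(g,h)$ on $M(L)$ and $(g_0,a)$ outside $M(5L)$. Let $\A_{L,a}$ be the corresponding energy. For $L$ large, we have $0<h_{L,a}\le h$ on $M(4L)$. The manifolds $M_L$ have uniformly bounded curvature and injectivity radius uniformly bounded below. Hence there are $c_I,v_I>0$ independent of $L$ with
\begin{equation}\label{iso}
P(E)\ge c_I|E|^{\frac{n-1}n}\quad\text{for }E\subset M_L,\ |E|\le v_I.
\end{equation}

Let $\Omega$ be an $f$-domain with boundary $\Sigma\neq\emptyset$, and let $d$ be the distance to the complement of $\Omega$. For $q\in\Sigma$, let $\gamma_q$ be the inward normal geodesic, $\ell(q)$ the largest $t$ with $d(\gamma_q(t))=t$, and $j(q,t)$ the Jacobian of $(q,t)\mapsto\gamma_q(t)$. Since the touching set of $\Sigma$ has zero area, the usual formula holds for continuous $\psi$:
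\begin{equation}\label{tube}
\int_\Omega\psi=\int_\Sigma\int_0^{\ell(q)}\psi(\gamma_q(t))\,j(q,t)\,dt\,dq.
\end{equation}
Suppose that $f(q)=a+o(1)$, with $a$ in a compact subset of $((n-1)\kappa,\infty)$, and that $\mathrm{Ric}\ge-(n-1)\kappa-o(1)$ within distance $\rho_a+1$ of $q$. Then the comparison theorem of Heintze-Karcher \cite{hk} gives
\begin{equation}\label{hk}
\ell(q)\le\rho_a+o(1),\qquad j(q,t)\le j_a(t)+o(1)\quad\text{for }t\le\ell(q),
\end{equation}
where $j_a(t):=v'(\rho_a-t)/v'(\rho_a)$ for $t\le\rho_a$, and $j_a(t):=0$ for $t>\rho_a$.

\begin{lem}\label{quant}
Let $g_k\to g_0$ in $C^2_{loc}(\M)$ and $f_k\to a>(n-1)\kappa$ locally uniformly. Let $\Omega_k$ be $f_k$-domains for $g_k$ which lie in a fixed ball and have bounded perimeters. Then, along a subsequence, $P(\Omega_k)\to m\,v'(\rho_a)$ and $|\Omega_k|\to m\,v(\rho_a)$ for an integer $m\ge1$.
\end{lem}
\begin{pf}
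By the monotonicity formula, we may assume $P(\Omega_k)\to m\,v'(\rho_a)$ for a real number $m>0$. On $\M$, the field $Y:=\sn(r)\partial_r$ and the function $V:=\sn'(r)\ge1$ satisfy $\nabla Y=V\,\mathrm{Id}$ and $\nabla V=\kappa Y$. Let $\nu$ be the outer normal of $\Sigma_k:=\partial\Omega_k$. The divergence theorem and the first variation formula give
$$\int_{\Sigma_k}\langle Y,\nu\rangle=n\int_{\Omega_k}V+o(1),\qquad(n-1)\int_{\Sigma_k}V=a\int_{\Sigma_k}\langle Y,\nu\rangle+o(1).$$
Furthermore, $V(\gamma_q(t))=V(q)\sn'(t)-\kappa\langle Y,\nu\rangle\sn(t)+o(1)$. These three relations imply
$$\int_{\Sigma_k}\int_0^{\rho_a}V(\gamma_q(t))\,j_a(t)\,dt\,dq=C_a\int_{\Omega_k}V+o(1),$$
where $C_a$ depends only on $n,\kappa,a$. The case of a ball of radius $\rho_a$ in $\M$ shows that $C_a=1$. Comparing with \eqref{tube} for $\psi=V$ and using \eqref{hk}, we obtain
\begin{equation}\label{l1}
\int_{\Sigma_k}\int_0^{\rho_a+1}\left|j(q,t)1_{\{t<\ell(q)\}}-j_a(t)\right|dt\,dq\longrightarrow0.
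\end{equation}
In particular $\ell\to\rho_a$ in measure. If $d_k$ is the distance to the complement of $\Omega_k$, then \eqref{l1} also gives
\begin{equation}\label{lev}
|\{d_k>\rho_a-s\}|\longrightarrow m\,v(s)\quad\text{for }0<s\le\rho_a.
\end{equation}
The case $s=\rho_a$ is the claim on the volume. It remains to see that $m$ is an integer.

We may assume $d_k\to d\le\rho_a$ uniformly. Let $O:=\{d=\rho_a\}$, and let $O_s$ be its open $s$-neighborhood. Since $O_s\subset\{d>\rho_a-s\}$, \eqref{lev} gives $|O_s|_0\le m\,v(s)$. Conversely, let $s'<s$, and choose $\epsilon>0$ with $\{d\ge\rho_a-2\epsilon\}\subset O_{(s-s')/2}$. Up to a set of volume $o(1)$, each point of $\{d_k>\rho_a-s'\}$ has the form $\gamma_q(t)$ with $\rho_a-s'<t\le\ell(q)$ and $\ell(q)>\rho_a-\epsilon$. Such a point is within $s'+o(1)$ of $\gamma_q(\ell(q))$, so it lies in $O_s$ for large $k$. Thus $m\,v(s')\le|O_s|_0$. We conclude that $|O_s|_0=m\,v(s)$ for all small $s$. Letting $s\to0$ shows first that $O$ is finite, and then that it has exactly $m$ points.
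\end{pf}

\noindent
A critical point of $\A_{L,a}$ could also be the complement of a $(-h)$-domain of $M$. The next lemma lets us avoid this.

\begin{lem}\label{sard}
The set $\mathcal V:=\{\A^{-h}(U):\ U\text{ is a $(-h)$-domain of }M\}$ has measure zero in $\R$.
\end{lem}
\begin{pf}
There are countably many closed manifolds up to diffeomorphism, and the smooth immersions of each into $M$ form a second countable space. So it suffices to consider the domains whose boundaries are small normal graphs over the boundary $\Sigma$ of a given one, with matching normals. Up to a constant, their energy is the area of the graph plus the signed integral of $h$ over the region swept out. This is a smooth functional on a neighborhood of $0$ in $C^{2,1/2}(\Sigma)$, and its Hessian is a self-adjoint elliptic operator. By the Lyapunov-Schmidt reduction, its values at small critical points are critical values of a smooth function of finitely many variables. Sard's theorem concludes the proof.
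\end{pf}

\begin{pro}\label{levels}
Assume that $M$ contains only finitely many $h$-domains, and let $\mathcal E$ consist of $0$ and their energies. Let $\Phi_0$ be an $\F$-continuous family of subsets of a fixed compact subset of $M$, parametrized by a compact polyhedral pair $(X,Z)$. Let $\W(L,a)$ be its width for $\A_{L,a}$ in $M_L$, and put $\beta:=\max_X\A\circ\Phi_0$. Suppose that there is
$$\alpha>\max\{0,\max_Z\A\circ\Phi_0\}$$
such that $\W(L,a)\ge\alpha$ for all large $L$ and all $a\in((n-1)\kappa,c_*]$. Then $e+m\omega\in[\alpha,\beta]$ for some $e\in\mathcal E$ and $m\in\N$.
\end{pro}
\begin{pf}
{\em Step 1: choice of the parameters.} By \eqref{blow}, we can fix $(n-1)\kappa<a'<a''\le c_*$ with $\omega_{a''}>\beta-\min\mathcal E$. For large $L$, we have $\alpha\le\W(L,a)\le\beta$, while $\int_{M_L}(h_{L,a''}-h_{L,a'})\to\infty$. So the continuous function $a\mapsto\W(L,a)+\int_{M_L}h_{L,a}$ is not constant on $[a',a'']$. By Lemma \ref{sard}, there are $L_k\to\infty$ and $a_k\in[a',a'']$ for which its value is not in $\mathcal V$. We may assume $a_k\to a_\infty$. Put $M_k:=M_{L_k}$ and $h_k:=h_{L_k,a_k}$. Corollary \ref{mm} gives an $h_k$-domain $\Omega_k\subset M_k$ of energy $\W(L_k,a_k)>0$. In particular, its boundary $\Sigma_k$ is not empty.

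\smallskip\noindent
{\em Step 2: the perimeters are bounded.} We have $a\int_0^{\rho_a}j_a=1-\omega_a/v'(\rho_a)<1$. Outside $M(R')$, for $R'$ and $k$ large, the curvature is close to $-\kappa$, the gradient of $h_k$ is small, and $a'\le h_k\le c+1$. Hence by \eqref{hk} there are $R',\ell_0,\delta>0$ such that, for large $k$,
\begin{equation}\label{thin}
\ell(q)<\ell_0,\qquad\int_0^{\ell(q)}h_k(\gamma_q(t))\,j(q,t)\,dt\le1-\delta\qquad\text{for }q\in\Sigma_k\setminus M(R').
\end{equation}
Choose $R''$ so that $M_k\setminus M(R'')$ is at distance greater than $2\ell_0$ from $M(R')$. Let $d_k$ be the distance to the complement of $\Omega_k$. At a point of $\Omega_k\setminus M(R'')$, we have $d_k>2\ell_0$ if a nearest point of $\Sigma_k$ lies in $M(R')$, and $d_k<\ell_0$ otherwise. Since $M_k\setminus M(R'')$ is connected, one of these two inequalities holds on all of it.

If $d_k>2\ell_0$ there, then $U:=M_k\setminus\overline\Omega_k\subset M(R'')$ is a $(-h)$-domain with $\A^{-h}(U)=\W(L_k,a_k)+\int_{M_k}h_k$. This contradicts Step 1. So $d_k<\ell_0$ outside $M(R'')$, and \eqref{tube} and \eqref{thin} give
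$$\beta\ge P(\Omega_k)-\int_{\Omega_k}h_k\ge\delta P(\Omega_k)-\int_{M(R'')}h.$$

\smallskip\noindent
{\em Step 3: decomposition.} By Step 2 and the monotonicity formula, $\Sigma_k$ is covered by a bounded number of unit balls. Moreover, $\Omega_k\setminus M(R'')$ lies within $\ell_0$ of $\Sigma_k$. So, along a subsequence, $\Omega_k=\Omega_k^0\cup\dots\cup\Omega_k^I$, where the pieces have bounded diameters and their mutual distances tend to infinity. The piece $\Omega^0_k$ stays in a compact subset of $M$. It is empty or an $h$-domain, so we may assume that its energy is a fixed $e\in\mathcal E$. The other pieces are nonempty and leave every $M(R)$. Near $\Omega^i_k$, $i\ge1$, we may assume that $h_k$ tends to a constant $c_i\in[a_\infty,c]$. By Lemma \ref{quant}, there are integers $m_i\ge1$ with
\begin{equation}\label{sum}
e+\sum_{i=1}^Im_i\,\omega_{c_i}\in[\alpha,\beta].
\end{equation}
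Thus $\omega_{c_i}<\omega_{a''}$, and therefore $c_i>a''\ge a_\infty$.

\smallskip\noindent
{\em Step 4: $c_i=c$.} Suppose $c_i<c$ and pick $x_k\in\Omega^i_k$. Since $a_\infty<c_i<c$, the point $x_k$ lies in an end and $r(x_k)/L_k\to s\in(1,2)$. Let $Q$ be the Killing field of $\M$ with $Q(x_k)=\partial_r$ and $\nabla Q(x_k)=0$. On sets at bounded distance from $x_k$ we have $Q(r)\to1$, because $r-r(x_k)$ converges to a Busemann function, which the flow of $Q$ shifts at unit speed. By \eqref{decg2}, the Lie derivative $\mathcal L_Qg=\mathcal L_Q(g-g_0)$ is $o(1/L_k)$ on these sets; note that $\nabla Q=0$ if $\kappa=0$. So the identity
$$\int_{\partial\Omega^i_k}\operatorname{div}_{\Sigma_k}Q=\int_{\Omega^i_k}\left(Q(h_k)+h_k\operatorname{div}Q\right)$$
gives $L_k\int_{\Omega^i_k}Q(h_k)\to0$. On the other hand, by \eqref{dech} and Lemma \ref{quant}, this quantity tends to $\zeta'(s)(c-a_\infty)\,m_i\,v(\rho_{c_i})\ne0$. This contradiction shows that $c_i=c$, and \eqref{sum} is the desired conclusion.
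\end{pf}

\section{Mapping configurations on circles into appropriate sublevels of $\A$}\label{secm}
In this section, we estimate the energy of unions of geodesic balls. These unions replace the convex combinations of bubbles of \cite{bc,mn}, and the radii replace the barycentric weights. We put $t_-:=\rho/2$ and fix $t_+\in(\rho,\rho+1)$ with $e_c(t_+)>0$.

\begin{pro}\label{upper}
There are $\delta_0>0$ and a positive nonincreasing function $\varepsilon(R)=o(1/\sn R)$ with the following property. For $R$ large, every $p\ge1$, all points $x_1,\dots,x_p$ of the first end with $r(x_i)\ge R$, and all $t_1,\dots,t_p\in[t_-,t_+]$, the set $\Omega:=\bigcup_iB(x_i,t_i)$ satisfies:\\
1) $\A(\Omega)\le p\,\omega+p\,\varepsilon(R)$.\\
2) If some $t_i\in\{t_-,t_+\}$, or if $d_g(x_i,x_j)\le t_-$ for some $i\ne j$, then $\A(\Omega)\le p\,\omega+p\,\varepsilon(R)-\delta_0$.\\
Moreover, $\Omega$ depends $\F$-continuously on the points and the radii.
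\end{pro}
\begin{pf}
By \eqref{decg}, the injectivity radius at $x$ tends to infinity with $r(x)$. By \eqref{decg2}, the sectional curvatures are $-\kappa+o(1/\sn r)$. Hence Rauch's comparison theorem and \eqref{dech} give a function $\varepsilon$ as stated with
\begin{equation}\label{one}
\A(B_i)\le e_c(t_i)+\varepsilon(R),\qquad B_i:=B(x_i,t_i).
\end{equation}
The ratio $v'/v$ is decreasing. So, by the isoperimetric inequality, a subset $E$ of a ball of radius $t_+$ in $\M$ has perimeter at least $|E|_0\,v'(t_+)/v(t_+)$. Since $v'(t_+)/v(t_+)>c$, there is $\mu_0>0$ such that, for $R$ large, $\A(E)\ge\mu_0|E|$ for all $E\subset B_i$. The submodularity of the perimeter then gives, for every bounded set $E$ of finite perimeter,
\begin{equation}\label{inter}
\A(E\cup B_i)\le\A(E)+\A(B_i)-\A(E\cap B_i)\le\A(E)+\A(B_i)-\mu_0|E\cap B_i|.
\end{equation}
Adding the balls one at a time, we obtain 1) from \eqref{one} and \eqref{inter}. If $t_i=t_\pm$, we gain $\omega-e_c(t_\pm)$ in \eqref{one}. If $d_g(x_i,x_j)\le t_-$, then $B_i\cap B_j$ contains a ball of radius $t_-/2$, and we gain a fixed amount in \eqref{inter}. This proves 2).

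Continuity in $L^1$ is clear, so it remains to prove upper semicontinuity of the perimeter. Along a convergent sequence of parameters, group together the balls which have the same limit. The union of a group is bounded by a radial graph over the limit sphere, given by a maximum of functions tending to zero in $C^1$. So the upper limit of $P(\Omega)$ is at most the sum, over the distinct limit balls, of the area of the part of the boundary not covered by the other open balls. Two distinct geodesic spheres can be tangent only on the geodesic through their centers, so they meet in a set of zero area. Hence this sum is the perimeter of the limit union.
\end{pf}

\noindent
For $p$ large, we define $R_0=R_0(p)$ and $\delta_p$ by
\begin{equation}\label{r0}
2\,\mathrm{length}(S^1)\,\sn(R_0)=p\,t_-,\qquad\delta_p:=p\,\varepsilon(R_0).
\end{equation}
Then $R_0\to\infty$ and $\delta_p\to0$ as $p\to\infty$. For $R_1>R_0$, we set
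$$X_p:=\left\{(\theta,t,R)\in S^p\times[t_-,t_+]^p\times[R_0,R_1]:\ \Pi(\theta)=0\right\}/\sigma_p,\qquad\Phi_0(\theta,t,R):=\bigcup_{i=1}^pB(R\theta_i,t_i).$$
Let $Z_p^-\subset X_p$ be the set where $R=R_0$, or some $t_i\in\{t_-,t_+\}$, or $\theta_i=\theta_j$ for some $i\ne j$. Let $Z_p^+$ be the set where $R=R_1$, and put $Z_p:=Z_p^-\cup Z_p^+$. The pair $(X_p,Z_p)$ is the quotient of a compact semialgebraic pair by a finite linear group, so it can be triangulated. The next corollary says that for large $p$ the interaction outweighs the sum of all the errors.

\begin{cor}\label{largep}
For $p$ large and every $R_1>R_0$, the map $\Phi_0$ is $\F$-continuous and
$$\max_{X_p}\A\circ\Phi_0\le p\,\omega+\delta_p,\qquad\max_{Z_p^-}\A\circ\Phi_0<p\,\omega,\qquad\max_{Z_p^+}\A\circ\Phi_0\le p\,\omega+p\,\varepsilon(R_1).$$
\end{cor}
\begin{pf}
If $\Pi(\theta)=0$, then all the $\theta_i$ lie in one fiber of $\pi|_S$, which is a point or a circle of radius at most one. By \eqref{r0}, the points $R_0\theta_i$ lie on a closed curve of $g$-length at most $p\,t_-$, so two of them are within distance $t_-$. The claims follow from Proposition \ref{upper} as soon as $\delta_p<\delta_0$.
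\end{pf}

\section{Topological argument for existence}\label{sect}
In this section, we show that if distant bubbles have energy greater than $\omega$, then the width of $\Phi_0$ stays strictly above $p\,\omega$. We first bound from below the energy of the sets which resemble $p$ separated bubbles.

\begin{lem}\label{barrier}
There are $v_0,b_0>0$ such that the following holds for $L$ large and $a\in((n-1)\kappa,c_*]$. Let $\xi_1,\dots,\xi_p$ be points of the first end with $\bar R\le r(\xi_i)\le3L$ such that the balls $D(\xi_i,\rho+3)$ are disjoint. Let $\Omega\in\mathcal C(M_L)$ satisfy
$$\m_{\xi_i}(\Omega)=0\ \text{ for all }i,\qquad\mathcal N:=\Big|\Omega\setminus\bigcup_iD(\xi_i,\rho+1)\Big|\le v_0.$$
Then $\A_{L,a}(\Omega)\ge\sum_i\varphi(\xi_i)+\eta\,\mathcal N$. If some $r(\xi_i)=3L$, then also $\A_{L,a}(\Omega)\ge\sum_i\varphi(\xi_i)+b_0$.
\end{lem}
\begin{pf}
We use a classical truncation. For $s\in[\rho+1,\rho+2]$, let $U_s:=\bigcup_iD(\xi_i,s)$ and $\mu(s):=|\Omega\setminus U_s|\le v_0$. For almost every $s$, the slice $\Omega\cap\partial U_s$ has area at most $2|\mu'(s)|$. So, if $v_0\le v_I$, \eqref{iso} gives
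$$P(\Omega)\ge P(\Omega\cap U_s)+c_I\,\mu(s)^{\frac{n-1}n}-4|\mu'(s)|.$$
If $8|\mu'|>c_I\mu^{(n-1)/n}$ held almost everywhere, then $\mu$ would be positive on $[\rho+1,\rho+2)$ and $\mu^{1/n}$ would drop by at least $c_I/(8n)$. This is impossible for $v_0$ small. Hence there is $s$ with
$$P(\Omega)\ge P(\Omega\cap U_s)+\tfrac{c_I}2\,\mu(s)^{\frac{n-1}n}.$$
The sets $E_i:=\Omega\cap D(\xi_i,s)$ satisfy $\sum_i|\m_{\xi_i}(E_i)|\le C\mu(s)$. Applying Lemma \ref{local} to each of them, we obtain
$$\A_{L,a}(\Omega)\ge\sum_i\varphi(\xi_i)+\eta\,\mathcal N+\Big(\tfrac{c_I}2\,\mu(s)^{\frac{n-1}n}-C\mu(s)\Big)+\sum_i\int_{E_i}(h-h_{L,a}).$$
The bracket is nonnegative for $v_0$ small, and so is each integral. If $r(\xi_i)=3L$, then $h-h_{L,a}\ge(c-c_*)/2$ on $E_i$, and $|E_i|\ge v(\rho)/2$ for $v_0$ small. So we can take $b_0:=(c-c_*)v(\rho)/4$.
\end{pf}

\begin{pro}\label{link}
Assume that $\varphi(x)>\omega$ whenever $r(x)$ is large. Then, for every sufficiently large power of two $p$, there are $b>0$ and $R_1>R_0$ such that the width of $\Phi_0$ on $(X_p,Z_p)$ satisfies
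$$\W(L,a)\ge p\,\omega+b>\max_{Z_p}\A\circ\Phi_0$$
for all large $L$ and all $a\in((n-1)\kappa,c_*]$.
\end{pro}
\begin{pf}
{\em Step 1: choice of the constants.} Fix $p$ as in Corollary \ref{largep}. Since $K_p$ is a compact set of configurations of distinct directions, we can fix $R_*\ge\bar R$ with two properties. First, $\varphi>\omega$ on $\{r\ge R_*\}$. Second, for $\vartheta\in K_p$ and $r_1,\dots,r_p\ge R_*$, the points
$$\xi_i:=r_i\vartheta_i$$
have mutual $g_0$-distances greater than $10(\rho+3)$. We put
$$b:=\min\Big\{\min_{r(x)=R_*}\varphi(x)-\omega,\ \eta v_0,\ b_0\Big\}>0.$$
Take $R_1>\max\{R_0,R_*+1\}$ with $p\,\varepsilon(R_1)<b$. In Step 4 we shall need $R_1$ larger still, independently of $L$ and $a$. Corollary \ref{largep} gives the second inequality of the proposition. Finally, let $L$ be so large that all the sets of the family $\Phi_0$ lie in $M(L)$.

\smallskip\noindent
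{\em Step 2: a family of low energy.} Suppose that $\W(L,a)<p\,\omega+b$. Taking a late term of a suitable admissible sequence, we find a map $\Phi$ and an $L^1$-continuous homotopy $\Psi$ from $\Phi$ to $\Phi_0$ with the following bounds. The energy $\A_{L,a}$ is less than $p\,\omega+b$ on $\Phi(X_p)$ and on $\Psi([0,1]\times Z_p^+)$, and it is less than $p\,\omega$ on $\Psi([0,1]\times Z_p^-)$. Extend $\Phi$ to $R\in[R_0,R_1+1]$ by
$$\Phi(\theta,t,R_1+s):=\Psi(s,(\theta,t,R_1)),\qquad0\le s\le1.$$
The extended map is $L^1$-continuous and $\sigma_p$-invariant, and it has three properties.
\begin{itemize}
\item[(i)] Its energy is everywhere less than $p\,\omega+b$.
\item[(ii)] Its energy is less than $p\,\omega$ if $R=R_0$, or some $t_i\in\{t_-,t_+\}$, or two of the $\theta_i$ coincide.
\item[(iii)] At $R=R_1+1$ it equals $\bigcup_iB(R_1\theta_i,t_i)$.
\end{itemize}

\noindent
{\em Step 3: an equivariant homotopy.} Let $\Gamma:=G_p\times\sigma_p$ act on
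$$\overline{\mathcal M}:=K_p\times[R_*,3L]^p\times S^p\times[t_-,t_+]^p.$$
Here $G_p$ permutes the pairs $(\vartheta_i,r_i)$, and $\sigma_p$ permutes the pairs $(\theta_i,t_i)$. Let $\mathcal M$ be the open subset where all $r_i$ and $t_i$ are interior and the $\theta_i$ are distinct. It is a manifold of dimension $(n-2)(p-1)+(n+1)p$, on which $\Gamma$ acts freely. On the closed subset $\{\Pi(\theta)=0\}$ of $\overline{\mathcal M}\times[R_0,R_1+1]$, we have the continuous functions
$$\m_i:=\m_{\xi_i}(\Phi(\theta,t,R)),\qquad\mathcal N:=\Big|\Phi(\theta,t,R)\setminus\bigcup_iD(\xi_i,\rho+1)\Big|.$$
At $R=R_1+1$ we define them for all $\theta$, using the formula in (iii). By Tietze's theorem and averaging over $\Gamma$, we extend them to all of $\overline{\mathcal M}\times[R_0,R_1+1]$, so that $\mathcal N$ is invariant and
$$\Theta_R:=(\Pi(\theta),\m_1,\dots,\m_p)$$
is equivariant. On the target, $\sigma_p$ acts on the first component and $G_p$ permutes the others. The target has the same dimension as $\mathcal M$.

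Consider the compact set $\mathcal Z:=\{\Theta=0,\ \mathcal N\le v_0\}\subset\overline{\mathcal M}\times[R_0,R_1+1]$. At its points $\Pi(\theta)=0$, so $\Phi(\theta,t,R)$ is defined and Lemma \ref{barrier} applies to it. By (i) and the definition of $b$, on $\mathcal Z$ we have $\mathcal N<v_0$ and $R_*<r_i<3L$. The energy on $\mathcal Z$ exceeds $p\,\omega$, so (ii) shows that $\mathcal Z\subset\mathcal M\times(R_0,R_1+1]$. Therefore the zero count of $\Theta_R$ on $\mathcal M\cap\{\mathcal N<v_0\}$ is defined, does not depend on $R$, and equals $0$.

\smallskip\noindent
{\em Step 4: the count at $R=R_1+1$.} At a zero of $\Theta_{R_1+1}$, each of the $p$ balls $D(\xi_i,\rho+2)$ meets one of the $p$ balls $B(R_1\theta_j,t_j)$. By Step 1, none of the latter meets two of the former. So, after a unique permutation in $\sigma_p$, the ball $D(\xi_i,\rho+2)$ meets $B(R_1\theta_i,t_i)$ and no other.

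On the set where this holds, let $z_i\in\R^n$ be the position of $R_1\theta_i$ in the normal coordinates at $\xi_i$. The $z_i$ are bounded, and
$$\m_i=\m_\infty(D(z_i,t_i))+o(1)\quad\text{uniformly as }R_1\to\infty.$$
By \eqref{refl}, for every $s\in[0,1]$ the map
$$(z,t)\longmapsto(1-s)\,\m_\infty(D(z,t))+s\,(t-\rho,z),\qquad t\in[t_-,t_+],$$
vanishes only at $(0,\rho)$. Hence, for $R_1$ large, every zero of $(1-s)\m_i+s(t_i-\rho,z_i)$ has $(z_i,t_i)$ as close to $(0,\rho)$ as we wish. In particular, $\mathcal N=0$ at all zeros of $\Theta_{R_1+1}$.

The count can thus be computed on $\mathcal U:=\{|z_i|<1\text{ for all }i\}\subset\mathcal M$, modulo the stabilizer of $\mathcal U$ in $\Gamma$, which is the diagonal copy of $G_p$. By the linear homotopy above, it equals the count of
$$\big(\Pi(\theta),\,(t_1-\rho,z_1),\dots,(t_p-\rho,z_p)\big).$$
The last $p$ components vanish exactly when $t_i=\rho$, $r_i=R_1$ and $\theta_i=\vartheta_i$ for all $i$, and they vanish regularly in the variables $(t_i,r_i,\theta_i)$. The remaining equation is $\Pi(\vartheta)=0$ on $K_p$. By Lemma \ref{cycle}, the count is $1$. This contradicts Step 3.
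\end{pf}

\begin{cor}\label{neg}
If $M$ contains only finitely many $h$-domains, then there are points $x$ of the first end, with $r(x)$ arbitrarily large, at which $\varphi(x)<\omega$.
\end{cor}
\begin{pf}
Suppose that $\varphi\ge\omega$ for $r$ large. By 1) of Lemma \ref{red} and the finiteness assumption, $\varphi$ has no critical point with $r$ large. So $\varphi>\omega$ for $r$ large. By Corollary \ref{largep} and Propositions \ref{link} and \ref{levels}, for every large power of two $p$ there are $e\in\mathcal E$ and $m\in\N$ with
$$0<e+(m-p)\,\omega\le\delta_p.$$
Since $\mathcal E$ is finite and $\delta_p\to0$, this is impossible.
\end{pf}

\noindent
We can now prove the results of the introduction. Theorem \ref{cmc} is the case $h\equiv c$ of Theorem \ref{main}.

\medskip
\begin{pfn}{Theorem \ref{main}}
Assume that $M$ contains only finitely many $h$-domains, possibly none. By Corollary \ref{neg}, there is $x$ with $r(x)\ge\bar R$ and $\varphi(x)<\omega$. Consider the path $t\mapsto E_x(tw_x)$ on $X=[0,T]$, with $Z=\{0,T\}$. By 2) of Lemma \ref{red}, its maximal energy is $\varphi(x)$, and its energy on $Z$ is at most $0$. Fix $v_1>0$ small. Every late term of an admissible sequence passes through a set of volume $v_1$. So \eqref{iso} gives
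$$\W(L,a)\ge\alpha:=c_Iv_1^{\frac{n-1}n}-v_1\sup_Mh>0.$$
By Proposition \ref{levels}, there are $e\in\mathcal E$ and $m\in\N$ with $0<e+m\omega<\omega$. Then $e\ne0$ and $e<\omega$. So $e$ is the energy of an $h$-domain, as required.
\end{pfn}

\begin{pfn}{Theorem \ref{many}}
We take the end in the statement as the first end. By Corollary \ref{neg}, it suffices to show that $\varphi(x)\ge\omega$ for $r(x)$ large.

In case 1), choose $t$ so that $E:=E_x(tw_x)$ has volume $v(\rho)$. Then Lemma \ref{red} and the isoperimetric inequality give $\varphi(x)\ge\A(E)\ge\omega$.

In case 2), use affine coordinates near $x$ in which $g(x)$ is the Euclidean metric. On balls of fixed radius, $k:=g-g(x)$ has $C^2$ norm at most $\epsilon:=Cr(x)^{-1-\tau}$. Choose $t=1+o(1)$ so that $E:=E_x(tw_x)$ has Euclidean volume $v(\rho)$, and move the origin to the barycenter of $E$. Then $\partial E$ is the radial graph of $\rho+u$, with $u$ small in $C^1$. By Fuglede's inequality \cite{fu}, the Euclidean perimeter of $E$ exceeds that of $B:=\{|y|<\rho\}$ by at least $C^{-1}\|u\|^2_{H^1}$. The difference between $\A$ and the Euclidean energy changes by at most $C\epsilon\|u\|_{H^1}$ from $B$ to $E$. Hence
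$$\varphi(x)\ge\A(E)\ge\A(B)-C\epsilon^2.$$
Let $\psi:=(\rho^2-|y|^2)/(4\rho)$. Since $c=(n-1)/\rho$, two integrations by parts give
$$\int_B\psi\,(\partial_i\partial_jk_{ij}-\Delta\operatorname{tr}k)\,dy=\frac c2\int_B\operatorname{tr}k\,dy-\frac12\int_{\partial B}\left(\operatorname{tr}k-k(\nu,\nu)\right).$$
The left side is $\int_B\psi R_g\,dy+O(\epsilon^2)$, and the right side is $\omega-\A(B)+O(\epsilon^2)$. Therefore
$$\varphi(x)\ge\omega-\int_B\psi R_g\,dy-Cr(x)^{-2-2\tau},$$
which exceeds $\omega$ for $r(x)$ large.
\end{pfn}

\end{document}
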